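\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\N}{\mathfrak{N}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\tr}{tr}

\title{The Kervaire invariant and vector fields\\ on non-bounding manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a closed $d$-manifold, $d\geq 3$, with $d-2$ independent vector fields and a non-zero Stiefel--Whitney number exists if and only if there is a framed $(d-2)$-manifold of Kervaire invariant one. Hence such manifolds exist exactly for $d=4,8,16,32,64,128$. The proof rests on an index formula, valid in all dimensions, for manifolds with $2^{j+1}-2$ vector fields. The formula gives cobordism obstructions to vector fields that are independent of the top Stiefel--Whitney classes, in the oriented case already for six fields. In the opposite direction, we construct non-bounding manifolds with $d-3$ vector fields for infinitely many $d$, and generators of the unoriented cobordism ring with $d-O(\log d)$ vector fields. The logarithmic order is best possible.
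\end{abstract}

\section{Introduction}\label{intro}
How many pointwise linearly independent vector fields can a closed smooth $d$-manifold $M$ have? For a survey of this old question, see \cite{Thomas}. Many of the known obstructions, such as the signature conditions of Atiyah and Dupont \cite{AD}, are cobordism invariants. This leads to the problem of deciding which cobordism classes contain a manifold with $r$ independent vector fields.

If $M$ has $r$ such fields, then $w_i(M)=0$ for $i>d-r$. So the following condition on the cobordism class is necessary.

\begin{defi}
A closed $d$-manifold satisfies $(W_r)$ if all its Stiefel--Whitney numbers with a factor $w_i$, $i>d-r$, are zero.
\end{defi}

For $r=1$ the condition is sufficient in the unoriented cobordism ring $\N_*$, by Conner and Floyd \cite{CF}. The question of its sufficiency for larger $r$ goes back to Stong \cite{Stong}. He and Koschorke \cite{Kos} treated small values of $r$.

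B\"okstedt, Dupont and Svane \cite{BDS} approached the problem through the Thom spectra $MT(d)$ of \cite{GMTW}. They defined an invariant
\[
\beta^r(M)\in\pi_d\big(MT(d)/MT(d-r)\big),
\]
in an oriented and an unoriented version. For $r<\frac d2$ it vanishes exactly when $M$ is Reinhart cobordant to a manifold with $r$ independent vector fields \cite{BS}. By Adams spectral sequence computations they identified $\beta^4$ for oriented manifolds, and with it the top obstruction to four, five and six fields in even dimensions. The groups involved are built from the first $r$ stable stems, so this method is confined to small $r$.

Our aim is to obtain results for arbitrarily large $r$. If $M$ has $r$ independent fields, then one more generic field depends on them along a framed $r$-manifold. For $r=0$ this is a finite set, and its parity is $w_d[M]$. For $r=2^{j+1}-2\geq6$, we show that its preimage in the orientation cover of $M$ has Kervaire invariant equal to a Stiefel--Whitney number of $M$. This settles the unoriented problem for $r=d-2$. Table \ref{tab} compares the outcome with what $(W_r)$ predicts. Throughout, \emph{non-bounding} means non-zero in $\N_*$.

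\begin{table}[h]
\centering
\begin{tabular}{lcll}
\hline
 & $r$ & $d$ allowed by $(W_r)$ & $d$ that occur\\
\hline
all manifolds & $d-2$ & $2^{j+1}$, $j\geq1$ & $4,8,16,32,64,128$\\
orientable manifolds & $d-3$ & $2^{j+1}+1$, $j\geq 1$ & $5$\\
\hline
\end{tabular}
\caption{Non-bounding $d$-manifolds with $r>0$ independent vector fields.}\label{tab}
\end{table}

The index formula is proved in Section \ref{constr}. In Section \ref{cal} we determine the classes allowed by $(W_r)$ in the two cases of the table and decide which are realized. The realization uses Eccles's description of the Kervaire invariant by double points \cite{Eccles}, see also \cite{CJM}. It also uses bundles of projective planes, which appear in \cite{Stong} and underlie the splitting of $MTO(2)$ by Kashiwabara and Zare \cite{KZ}. Section \ref{large} draws the consequences for $\beta^r$. In Section \ref{many} we use Mahowald's elements $\eta_j$ to construct non-bounding manifolds with many vector fields.

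The main results are the following three theorems.

\begin{thm}\label{A}
Let $d\geq3$. There is a non-bounding $d$-manifold with $d-2$ independent vector fields if and only if there is a framed $(d-2)$-manifold of Kervaire invariant one, that is, if and only if
\[
d=4,\ 8,\ 16,\ 32,\ 64\ \text{or}\ 128.
\]
In each of these dimensions its cobordism class is unique.
\end{thm}

\begin{thm}\label{B}
Let $r=2^{j+1}-2$ with $j\geq2$. There is an explicit class $\kappa_j\in H^r(BO;\Z/2)$ such that every closed $d$-manifold $M$ with $r$ independent vector fields determines a framed $r$-manifold of Kervaire invariant $\kappa_jw_{d-r}[M]$. This number is zero if $M$ is orientable or if $j\geq7$.

Neither vanishing statement follows from $(W_r)$. In particular, $(W_{254})$ is not sufficient in $\N_d$ for any $d\geq256$, and $(W_6)$ is not sufficient in oriented cobordism for any $d\equiv1\bmod4$ with $d\geq9$.
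\end{thm}

\begin{thm}\label{C}
For $d=2^j+4$, $j\geq3$, the largest number of independent vector fields on a non-bounding $d$-manifold is $d-3$. For every $d\geq4$, this number lies between $d-4\log_2d-4$ and $d-\alpha(d)$, where $\alpha(d)$ counts the ones in the binary expansion of $d$. Moreover, $\N_*$ has polynomial generators $M^d$ with at least $d-4\log_2d-2$ independent vector fields.
\end{thm}

Theorem \ref{A} follows from Proposition \ref{classify} and Theorem \ref{equiv}, Theorem \ref{B} from Theorems \ref{index} and \ref{stable}, and Theorem \ref{C} from Section \ref{gens}. The equivalence in Theorem \ref{A} does not use the solution of the Kervaire invariant problem, but the list of dimensions does. We claim no priority for the bare statement that $(W_r)$ can fail to be sufficient. The point is to identify the obstruction and to show that it is the only one in codimension two.

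\section{Construction of the obstruction}\label{constr}
Section \ref{framed} collects the facts we use about framed manifolds. In Section \ref{quad} we express the Kervaire quadratic form as a characteristic number, and in Section \ref{formula} we prove the index formula.

Manifolds are smooth and closed, and cohomology has coefficients in $\F=\Z/2$. A framing is a trivialization of the stable tangent bundle. We write
\[
m=2^j-1,\qquad\text{so that}\qquad 2m=2^{j+1}-2.
\]
If a bundle $V$ has $w(V)=\prod(1+x_i)$ formally, we call the $x_i$ its roots and put
\[
s_a(V)=\sum_ix_i^a,\qquad s_{a,a}(V)=\sum_{i<l}x_i^ax_l^a.
\]
A class is \emph{hit} if it is a sum of classes $\Sq^iu$ with $i>0$. Hit classes evaluate to zero on any manifold with $w=1$, since its positive Wu classes vanish.

\subsection{Framed manifolds}\label{framed}
Let $j\geq1$ and let $N$ be a framed $2m$-manifold, with fundamental class $[N]\in\pi_{2m}^s(N_+)$. We use the following known results.

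\begin{itemize}
\item[(K1)] The reduced group $\pi^s_{2m}(K(\Z/2,m))$ is $\Z/2$. The function $q(u)=u_*[N]$ on $H^m(N)$ satisfies $q(u+v)=q(u)+q(v)+uv[N]$. Its Arf invariant is the Kervaire invariant $K(N)$, which is a homomorphism on framed cobordism \cite{Browder,Brown}.

\item[(K2)] Let $g:N\to O(l)$, and let $E_g$ be the bundle over $S^1\times N$ with clutching function $g$. Write its Wu class as $v_{m+1}(E_g)=\theta\times v$, where $\theta$ generates $H^1(S^1)$. Changing the framing by $g$ changes $q$ to $u\mapsto q(u)+uv[N]$, and hence adds $q(v)$ to $K(N)$ \cite{Brown,JR}.

\item[(K3)] Let $\lambda:\Sigma^\infty\R P^\infty\to S^0$ be the transfer. After localization at $2$, the map $Q\R P^\infty\to Q_0S^0$ has a section \cite{KP}. In particular, every $2$-primary framed cobordism class of positive dimension contains a double cover of a framed manifold, with the induced framing.

\item[(K4)] Framed manifolds of Kervaire invariant one and positive dimension exist only in dimensions $2^{j+1}-2$ \cite{Browder}. They exist for $1\leq j\leq6$ \cite{MT,BJM,LWX} and do not exist for $j\geq7$ \cite{HHR}.
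\end{itemize}

Given a bundle $V\to N$, choose a complement $V^\perp$. Let $N_V$ denote $N$ with the framing changed by the automorphism $(-1)\oplus1$ of the trivial bundle $V\oplus V^\perp$. Then $(N_V)_{V'}=N_{V\oplus V'}$. The next lemma is essentially contained in \cite{JR}.

\begin{lem}\label{twist}
We have $K(N_V)=K(N)+q(s_m(V))$. If $L\to N$ is a line bundle and $S(L)$ is the associated double cover, then
\[
K(S(L))=K(N)+K(N_L)=q(w_1(L)^m).
\]
\end{lem}

\begin{proof}
The clutched bundle is $(V\otimes\mu)\oplus V^\perp$, where $\mu$ is the M\"obius bundle. As $\theta^2=0$, its total Stiefel--Whitney class is
\[
\prod_i\frac{1+x_i+\theta}{1+x_i}=1+\theta\sum_i\frac1{1+x_i}.
\]
Since $m+1$ is a power of $2$, $v_{m+1}$ equals $w_{m+1}$ modulo products, and products vanish here. So $v=s_m(V)$ in (K2), which proves the first formula.

Let $p:L\to N$ be the projection. The tangent bundle of the total space is $p^*TN\oplus p^*L$, so the zero set of a transverse section of $p^*L$ is framed. Consider the sections $e\mapsto(|e|^2-c)e$ for $-1\leq c\leq1$. All their zeros lie in the unit disk bundle. For $c=-1$ the zero set is $N$, with positive derivative. For $c=1$ it consists of $N$ with negative derivative and $S(L)$ with positive derivative. Hence $N$ is framed cobordant to $N_L\sqcup S(L)$.
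\end{proof}

\begin{lem}\label{parallel}
A framed manifold of even dimension $r\geq4$ with a map to a connected space is framed cobordant, over that space, to a connected parallelizable manifold.
\end{lem}

\begin{proof}
Take the connected sum of the components. The Euler characteristic is even because $w_r=0$. It can be made zero by connected sums with copies of $S^1\times S^{r-1}$ and $S^2\times S^{r-2}$, carrying bounding framings and constant maps. A stably trivial $r$-plane bundle over a connected oriented $r$-manifold, $r$ even, is trivial when its Euler number is zero.
\end{proof}

\subsection{The quadratic construction}\label{quad}
For a pointed CW complex $X$, let $D_2X=(E\Z/2)_+\wedge_{\Z/2}(X\wedge X)$. We recall the stable Hopf invariant in its equivariant form, compare \cite{Crabb}. The tom Dieck splitting gives a natural exact sequence
\[
0\to\pi_n^s(D_2X)\to\pi_n^{\Z/2}(X\wedge X)\to\pi_n^s(X)\to0.
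\]
The second map takes fixed points. The first map, followed by forgetting the action, is the transfer.

A class $z\in\pi_n^s(X)$ has two lifts to the middle group, namely $\Delta_X\circ z$ and $(z\wedge z)\circ\Delta_{S^n}$. Their difference defines $H(z)\in\pi_n^s(D_2X)$. The function $H$ is natural for pointed maps, and $H(0)=0$. For $n>0$ the diagonal of $S^n$ is null-homotopic once the action is forgotten. Therefore
\begin{equation}\label{trH}
\langle\tr(u\otimes v),H(z)\rangle=\langle uv,z\rangle,
\end{equation}
where $\tr$ is the transfer in cohomology.

Let $t$ generate $H^1(B\Z/2)$, and let $P(u)\in\widetilde H^{2k}(D_2X)$ be the external Steenrod power of $u\in\widetilde H^k(X)$. We need these standard formulas, see e.g.\ \cite{Milgram}:
\begin{equation}\label{Pform}
\begin{gathered}
P(uv)=P(u)P(v),\qquad P(u+v)=P(u)+P(v)+\tr(u\otimes v),\qquad t\cdot\tr=0,\\
\Sq^1P(u)=k\,tP(u)+\tr(u\otimes\Sq^1u),\\
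\Sq^2P(u)=\tbinom k2t^2P(u)+P(\Sq^1u)+\tr(u\otimes\Sq^2u).
\end{gathered}
\end{equation}

Now take $X=N_+$ for a framed $2m$-manifold $N$. Then $H([N])$ is represented by a framed $2m$-manifold $N'$ with a map
\[
N'\to E\Z/2\times_{\Z/2}(N\times N).
\]
It plays the role of the double point manifold in \cite{Eccles}.

\begin{lem}\label{qP}
For $u\in H^m(N)$ we have $q(u)=P(u)[N']$.
\end{lem}

\begin{proof}
Apply naturality to $u:N_+\to K(\Z/2,m)$. This shows that $P(u)[N']=f(q(u))$ for a function $f:\Z/2\to\Z/2$ which is independent of $N$ and has $f(0)=0$. By \eqref{trH} and \eqref{Pform},
\[
f(q(u+v))+f(q(u))+f(q(v))=uv[N].
\]
The right side can be non-zero on $S^m\times S^m$, so $f$ is the identity.
\end{proof}

The following is a case of a formula of Jones \cite{Jones}.

\begin{cor}\label{qSq}
For $y\in H^{m-1}(N)$ we have $q(\Sq^1y)=(y\Sq^2y)[N]$.
\end{cor}

\begin{proof}
The degree of $y$ is even, so $t^2P(y)=\Sq^1(tP(y))$. By \eqref{Pform}, the class $P(\Sq^1y)+\tr(y\otimes\Sq^2y)$ is therefore hit. Evaluate it on $N'$ and use Lemma \ref{qP} and \eqref{trH}.
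\end{proof}

\subsection{The index formula}\label{formula}
Let $j\geq2$ and $a=2^{j-1}-1$. Then $a$ is odd and $m=2a+1$.

\begin{defi}\label{kappa}
The stable characteristic class $\kappa_j$ of degree $2m$ is
\[
\kappa_j(V)=y\Sq^2y,\qquad\text{where } y=s_{a,a}(V\oplus\det V).
\]
\end{defi}

For example, $\kappa_2=(w_2+w_1^2)^3$.

We say that a $d$-manifold $M$ has $r$ \emph{stable vector fields} if there is an isomorphism
\[
TM\oplus\R^l\cong\xi\oplus\R^{r+l}
\]
with $\xi$ of rank $d-r$. This holds if $M$ has $r$ independent vector fields, and it implies $(W_r)$.

Fix such an isomorphism. Let $\sigma$ be a section of $\xi$ transverse to zero, with zero set $N$. Its derivative identifies the normal bundle of $N$ with $\xi$. Thus $TN\oplus\xi\oplus\R^l\cong\xi\oplus\R^{r+l}$ over $N$, and adding a complement of $\xi$ frames $N$. Let $\widetilde N$ be the preimage of $N$ in the orientation cover of $M$, with the induced framing.

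\begin{thm}\label{index}
Let $r=2^{j+1}-2$ with $j\geq2$. If the $d$-manifold $M$ has $r$ stable vector fields, then
\[
K(\widetilde N)=\kappa_jw_{d-r}[M].
\]
This number is zero if $M$ is orientable or if $j\geq7$.
\end{thm}

\begin{proof}
Put $L=\det\xi\cong\det TM$, so that $\widetilde N=S(L_{\mid N})$. The section $-\sigma$ has the same zeros as $\sigma$ and the opposite derivative, so its framed zero set is $N_\xi$. A generic homotopy from $\sigma$ to $-\sigma$ gives a framed cobordism from $N$ to $N_\xi$ inside $M\times[0,1]$. The bundle $L$ is defined on this cobordism, so we may twist its framing by $L$. It follows that $N_L$ is framed cobordant to $N_{\xi\oplus L}$. By Lemma \ref{twist},
\[
K(\widetilde N)=K(N)+K(N_L)=K(N)+K(N_{\xi\oplus L})=q(s_m(\xi\oplus L)).
\]

Since $a$ is odd and $a+1$ is a power of $2$, every bundle satisfies
\[
\Sq^1s_{a,a}=\sum_{i\neq l}x_i^{a+1}x_l^a=s_m+s_{a+1}s_a=s_m+w_1^{a+1}s_a.
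\]
The bundle $\xi\oplus L$ is orientable. Hence $s_m(\xi\oplus L)=\Sq^1y$ with $y=s_{a,a}(\xi\oplus L)$, and Corollary \ref{qSq} gives $K(\widetilde N)=\kappa_j(\xi)[N]$. The formula follows because $N$ is Poincar\'e dual to $w_{d-r}(\xi)$ and $\xi$ is stably equivalent to $TM$.

If $M$ is orientable, then $\widetilde N$ consists of two copies of $N$, so $K(\widetilde N)=0$. For $j\geq7$, use (K4).
\end{proof}

\section{Calculations in low codimension}\label{cal}
We now look for cobordism classes on which the number in Theorem \ref{index} is non-zero. Section \ref{wu} translates $(W_r)$ into algebra, and Section \ref{planes} provides the examples. The unoriented case with $r=d-2$ is treated in Section \ref{unor}, and the orientable case with $r=d-3$ in Section \ref{or}.

\subsection{The Wu relations}\label{wu}
A linear form on one degree of a module over the Steenrod algebra will be called \emph{primitive} if it vanishes on hit elements. Let
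\[
Q_k=(x_1\cdots x_k)^{-1}\F[x_1,\dots,x_k],
\]
where the total square acts by the substitution $x_i\mapsto x_i+x_i^2$. Let $S_k\subseteq Q_k$ be the submodule of symmetric elements. Up to a shift of degree, $S_k$ is $H^*(MTO(k))$.

If $M^d$ satisfies $(W_{d-k})$, its Stiefel--Whitney numbers factor through $H^d(BO(k))$. They define a form on the part of $S_k$ of degree $d-k$ by
\[
\varphi_M\big(f/(x_1\cdots x_k)\big)=f[M].
\]
The Wu relations say that $(w^{-1}\Sq f)[M]=0$ when $\deg f<d$. This means exactly that $\varphi_M$ is primitive. By Thom's computation of $\N_*$ \cite{Thom}, $\varphi_M$ determines the cobordism class of $M$, and every primitive form arises in this way.

We also need $D=H^*(BSO(3))=\F[e_2,e_3]$, where $e_i$ is the $i$th Stiefel--Whitney class. It embeds in $\F[x,y]$ by means of the bundle with roots $x,y,x+y$. Thus
\[
e_2=x^2+xy+y^2,\qquad e_3=xy(x+y)=\Sq^1e_2,\qquad \Sq e_3=e_3(1+e_2+e_3).
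\]
For $f\in\F[x,y]$ of degree $2m$, let $c_j(f)$ be the coefficient of $x^my^m$. This is evaluation on $\R P^m\times\R P^m$, which has $w=1$, so $c_j$ is primitive. The next lemma is a known case of the hit problem, proved by Kameko's doubling argument, see \cite{WW}.

\begin{lem}\label{hit}
Let $j\geq0$.
\begin{itemize}
\item[(i)] The only non-zero primitive form on $\F[x,y]$ in degree $2m$ is $c_j$.
\item[(ii)] The only non-zero primitive form on $D$ in degree $2m$ is the restriction of $c_j$. It assigns to a polynomial in $e_2,e_3$ the coefficient of $e_2^m$. There is no non-zero primitive form on $D$ in a degree which is not of the form $2^{j+1}-2$.
\end{itemize}
\end{lem}

\begin{proof}
Put $p=xy$ in case (i) and $p=e_2$ in case (ii). A monomial of positive even degree is either a square, and hence hit, or of the form $pg^2$. Moreover
\[
\Sq^{2i}(pg^2)=p(\Sq^ig)^2+(p\Sq^{i-1}g)^2.
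\]
So a primitive form $\psi$ in degree $2n>0$ is determined by the form $g\mapsto\psi(pg^2)$, which is primitive in degree $n-1$. By induction on $j$, a primitive form in degree $2m$ vanishes on every monomial except possibly $p^m$. Also $c_j(e_2g^2)=c_{j-1}(g)$, so $c_j(e_2^m)=1$.

For the last claim, it is enough to show that all elements of odd degree in $D$ are hit. They are spanned by the elements
\[
e_3g^2=\Sq^1(e_2g^2)\qquad\text{and}\qquad e_2e_3g^2=\Sq^2(e_3g^2)+\Sq^1\big(e_2(\Sq^1g)^2\big).\qedhere
\]
\end{proof}

For $j\geq2$, the class $\kappa_j$ of the universal oriented $3$-plane bundle satisfies
\begin{equation}\label{kmod}
\kappa_j\equiv e_2^m \pmod{e_3}.
\end{equation}
To see this, evaluate at the roots $x,x,0$. Then $e_2=x^2$, $s_{a,a}=x^{2a}$ and $\Sq^2x^{2a}=x^{2a+2}$.

\subsection{Bundles of projective planes}\label{planes}
For a $2$-plane bundle $\eta\to B$, let $\pi:E(\eta)\to B$ be the projective bundle of $\eta\oplus\R$. Let $\tau$ be its tangent bundle along the fibers, so that $TE(\eta)\cong\tau\oplus\pi^*TB$.

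\begin{defi}
Let $X_j=E(L_1\oplus L_2)$, where $L_1,L_2$ are the two canonical line bundles over $\R P^m\times\R P^m$. It has dimension $2m+2=2^{j+1}$.
\end{defi}

\begin{prop}\label{Xj}
The manifold $X_j$ is non-bounding and satisfies $(W_{2m})$. For $j\geq2$, we have $\kappa_jw_2[X_j]=1$.
\end{prop}

\begin{proof}
The base has $w=1$, so $w(X_j)=w(\tau)$. This gives $(W_{2m})$.

Take a quadratic form on $L_1\oplus L_2\oplus\R$ with three distinct constant eigenvalues on the summands. Its fiberwise gradient is a transverse section of $\tau$, vanishing on the three sections of $\pi$ defined by the summands. On each of these, $\tau\oplus\det\tau$ has the roots $x,y,x+y$. Hence for $g\in D$ of degree $2m$,
\[
\big(g(\tau\oplus\det\tau)\,w_2(\tau)\big)[X_j]=3c_j(g).
\]
By Lemma \ref{hit} and \eqref{kmod}, this is $1$ for $g=e_2^m$ and, when $j\geq2$, for $g=\kappa_j$.
\end{proof}

\begin{prop}\label{samebundle}
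Let $B$ be a framed $2m$-manifold and $\eta\to B$ a $2$-plane bundle with $w_2(\eta)^m[B]=1$. Then $E(\eta)$ is cobordant to $X_j$.
\end{prop}

\begin{proof}
Write $\bar g(x,y)=g(y,x)$. The form $g\mapsto(g+\bar g)(\eta)[B]$ on $\F[x,y]$ is primitive and vanishes on $(xy)^m$, so it is zero by Lemma \ref{hit}. Every symmetric $f$ of degree $2m$ can be written as $c_j(f)(xy)^m+g+\bar g$. Therefore $f(\eta)[B]=c_j(f)$.

Each Stiefel--Whitney number of $E(\eta)$ is obtained by integrating a characteristic class of $\tau$ along the fibers and evaluating on $[B]$. The fiber integral is a universal symmetric polynomial in the roots of $\eta$. The same holds for $X_j$, so the numbers agree.
\end{proof}

\subsection{The unoriented case}\label{unor}

\begin{prop}\label{classify}
Let $M$ be a non-bounding $d$-manifold satisfying $(W_{d-2})$, where $d\geq2$. Then $s_d[M]=1$, $d=2^{j+1}$ for some $j\geq 0$, and $M$ is cobordant to $X_j$.
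\end{prop}

\begin{proof}
Define a primitive form on $Q_2$ by $\psi(g)=\varphi_M(g+\bar g)$. Then
\[
\psi(x^{-1}y^{d-1})=\psi(x^{d-1}y^{-1})=s_d[M].
\]
Extend $\psi$ to $(xy)^{-1}\F[[x,y]]$ by applying it to the part of degree $d-2$. Primitivity says that $\psi\circ\Sq=\psi$.

The series $u=y+y^2+y^4+\cdots$ satisfies $\Sq u=y$, and $\Sq x^{-1}=x^{-1}+1+x+\cdots$. For $0\leq b\leq d$ we get
\begin{equation}\label{chi}
\psi(x^{d-b-1}y^{b-1})=\psi\big(\Sq(x^{-1}u^{b-1})\big)=\psi(x^{-1}u^{b-1})=\epsilon_b\,s_d[M],
\end{equation}
where $\epsilon_b$ is the coefficient of $y^{d-1}$ in $u^{b-1}$.

Suppose $s_d[M]=0$. Then $\varphi_M$ vanishes on all elements $g+\bar g$. In degree $d-2$ these span $S_2$, except that $(xy)^{d/2-1}$ must be added when $d$ is even. That monomial differs from the hit element $\Sq^d(x^{-1}y^{-1})$ by an element $g+\bar g$. So $\varphi_M=0$, a contradiction.

Thus $s_d[M]=1$, and \eqref{chi} with $b=0$ gives $\epsilon_0=1$. From $u+u^2=y$ we get $u^{-1}=y^{-1}(1+u)$. Hence $\epsilon_0=1$ only if $d$ is a power of $2$.

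Finally, what we have proved applies to $X_j$ as well. So $M\sqcup X_j$ satisfies $(W_{d-2})$ and has $s_d=0$. It must therefore bound.
\end{proof}

\begin{thm}\label{equiv}
Let $r=2^{j+1}-2$ with $j\geq1$. The following are equivalent:
\begin{itemize}
\item[(i)] $X_j$ is cobordant to an $\R P^2$-bundle over a connected parallelizable manifold.
\item[(ii)] $X_j$ is cobordant to a manifold with $r$ independent vector fields.
\item[(iii)] $X_j$ is cobordant to a manifold with $r$ stable vector fields.
\item[(iv)] There is a framed $r$-manifold of Kervaire invariant one.
\end{itemize}
\end{thm}

\begin{proof}
For $j=1$ all four statements hold, the torus serving in both (i) and (iv). Let $j\geq2$. Clearly (i) implies (ii), and (ii) implies (iii). By Theorem \ref{index} and Proposition \ref{Xj}, (iii) implies (iv).

Assume (iv). After multiplying by an odd number, we may assume that the framed cobordism class is $2$-primary. By (K3) it contains $S(L)$ for a line bundle $L$ over a framed manifold $N$. Put $x=w_1(L)$. Lemma \ref{twist} gives $q(x^m)=1$.

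Let $N'$ be as in Section \ref{quad}, and let $\eta$ be the pullback to $N'$ of the $2$-plane bundle $E\Z/2\times_{\Z/2}(L\times L)$. The Thom class of the latter is the external power of the Thom class of $L$, so $w_2(\eta)=P(x)$. By Lemma \ref{qP},
\[
w_2(\eta)^m[N']=P(x^m)[N']=q(x^m)=1.
\]
By Lemma \ref{parallel}, applied to the classifying map of $\eta$, we may take $N'$ connected and parallelizable. Now Proposition \ref{samebundle} gives (i).
\end{proof}

Together with Proposition \ref{classify} and (K4), this proves Theorem \ref{A}.

Let us grade $MTO(k)$ as in \cite{BDS}, with Thom class in degree zero. By the Pontryagin--Thom construction, the image of $\pi_d(MTO(k))\to\N_d$, $d\geq k$, consists of the classes of manifolds with $d-k$ stable vector fields. Moreover, the total space of a smooth bundle over a framed $r$-manifold has $r$ stable vector fields. We obtain:

\begin{cor}
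For $d>0$, the image of $\pi_d(MTO(2))\to\N_d$ is $\Z/2$ if $d=2,4,8,\dots,128$, and zero otherwise. A smooth bundle of closed surfaces over a framed $r$-manifold, $r>0$, with non-bounding total space exists exactly for $r=2,6,14,30,62,126$.
\end{cor}

\subsection{The orientable case}\label{or}

\begin{prop}\label{Yj}
For each $j\geq1$, there is an orientable manifold $Y_j$ of dimension $2m+3$ whose only non-zero monomial Stiefel--Whitney number is $w_2^mw_3$. It satisfies $(W_{2m})$, and $\kappa_jw_3[Y_j]=1$ for $j\geq2$. Every non-bounding orientable $d$-manifold satisfying $(W_{d-3})$, $d\geq3$, equals some $Y_j$ in $\N_*$.
\end{prop}

\begin{proof}
Setting $w_1=0$ maps $S_3$ onto $e_3^{-1}D$. We claim that the coefficient of $e_2^m$ is a primitive form on this module in degree $2m$. It suffices to test $\Sq^1$ and the even squares, since they generate the Steenrod algebra. All elements of even degree lie in $D$, where Lemma \ref{hit} applies. The only monomial of degree $2m-1$ outside $D$ is $e_2^{m+1}e_3^{-1}$, and $\Sq^1$ annihilates it because $m+1$ is even. This proves the claim.

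By Section \ref{wu}, there is a cobordism class with the stated numbers. Those with a factor $w_1$ vanish, so it contains an orientable manifold by Wall \cite{Wall}. The value of $\kappa_jw_3$ follows from \eqref{kmod}.

Let $M$ be as in the last statement, so $d>3$ because $\N_3=0$. The form $g\mapsto(g(w_2,w_3)w_3)[M]$ on $D$ is primitive. If it were zero, $M$ would satisfy $(W_{d-2})$. Then $d$ would be a power of $2$ and $1=s_d[M]=w_1^d[M]$, contradicting orientability. So by Lemma \ref{hit}, $d=2m+3$ and the form agrees with that of $Y_j$. As $d$ is odd, every monomial in $w_2,w_3$ of degree $d$ has a factor $w_3$. Hence all numbers agree.
\end{proof}

\begin{cor}
A non-bounding orientable $d$-manifold with $d-3$ independent vector fields, $d\geq 3$, exists only for $d=5$.
\end{cor}

\begin{proof}
Theorem \ref{index} excludes the classes $Y_j$ with $j\geq2$.
\end{proof}

Dimension $5$ does occur. The manifold $(SU(3)/SO(3))\,\#\,(S^1\times S^4)$ is non-bounding, and both $w_4$ and its real semi-characteristic vanish. So it has two independent vector fields by \cite{AD}.

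\section{Cobordism obstructions in high dimensions}\label{large}
The examples of Section \ref{cal} have $r$ close to $d$. Taking products moves them into the range $r<\frac d2$ studied in \cite{BDS}.

\begin{thm}\label{stable}
Let $r=2^{j+1}-2$ with $j\geq2$, and let $l\geq0$. The manifolds
\[
X_j\times(\R P^2)^l,\qquad Y_j\times(\R P^2)^l,\qquad Y_j\times(\C P^2)^l
\]
satisfy $(W_r)$ and have $\kappa_jw_{d-r}=1$, where $d$ is their dimension. Moreover:
\begin{itemize}
\item[(i)] The first is cobordant to a manifold with $r$ independent vector fields if and only if $j\leq6$.
\item[(ii)] For $j\geq7$, none of them is cobordant to a manifold with $r$ stable vector fields.
\item[(iii)] For every $j\geq2$, the third is orientable but is not cobordant to an orientable manifold with $r$ stable vector fields.
\end{itemize}
\end{thm}

\begin{proof}
Let $A$ have dimension $r+k$ and satisfy $(W_r)$, and let $A'$ have dimension $k'$. For $i>k+k'$, every term in the Whitney formula for $w_i(A\times A')$ contains a class $w_h(A)$ with $h>k$. So the product satisfies $(W_r)$. For $i=k+k'$, the only term without such a factor is $w_k(A)w_{k'}(A')$. Hence
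\[
\kappa_jw_{k+k'}[A\times A']=\kappa_jw_k[A]\cdot\chi(A')\bmod 2.
\]
The first claim now follows from Propositions \ref{Xj} and \ref{Yj}. Theorem \ref{index} gives (ii) and (iii). The remaining part of (i) follows from Theorem \ref{equiv} and (K4).
\end{proof}

The first two families cover all dimensions $d\geq r+2$. Taking $j=7$ in (ii) and $j=2$ in (iii) completes the proof of Theorem \ref{B}.

\begin{cor}
Let $r=2^{j+1}-2\leq d$. If $\kappa_jw_{d-r}[M]\neq0$, then $\beta^r(M)\neq0$. This holds for $j\geq2$ in the oriented theory and for $j\geq7$ in the unoriented theory.
\end{cor}

\begin{proof}
By definition, $\beta^r(M)$ is the image of the class of $M$ in $\pi_d(MT(d))$. If it vanishes, that class lifts to $\pi_d(MT(d-r))$. Then $M$ is cobordant to a manifold with $r$ stable vector fields, which is oriented in the oriented theory. Apply Theorem \ref{index}.
\end{proof}

\begin{rem}
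For oriented manifolds and $r=6$, the obstruction is $w_2^3w_{d-6}[M]$. When $d\equiv1\bmod4$, it is shown in \cite{BDS} that $\beta^4$ consists of $w_2w_{d-2}[M]$ and the real semi-characteristic. Thus $Y_2\times(\C P^2)^l$, after adding a disjoint sphere if necessary, satisfies $(W_6)$ and $\beta^4=0$, but has $\beta^6\neq0$.
\end{rem}

\section{Non-bounding manifolds with many vector fields}\label{many}
The finiteness in Theorem \ref{A} is special to codimension two. To show this, we obtain suitable parallelizable manifolds in Section \ref{eta} and form projective bundles over them in Section \ref{gens}.

\subsection{A family of parallelizable manifolds}\label{eta}
In this subsection spectra are localized at $2$. Let $j\geq4$ and $k=2^{j-3}$. Let $F$ be the $k$th Snaith summand of $\Omega^2S^9$. It is the suspension spectrum of a finite complex with reduced homology in degrees $7k$ to $8k-1$. We use two facts.

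\begin{itemize}
\item[(M1)] There are maps $g:S^{2^j}\to F$ and $f:F\to S^0$ whose composite $\eta_j$ is detected by $h_1h_j$. In particular, it has Adams filtration exactly two \cite{Mah}.
\item[(M2)] The spectrum $F$ is a suspended Brown--Gitler spectrum \cite{BP}. Its Spanier--Whitehead dual, suspended $2^j$ times, is the dual Brown--Gitler spectrum $T=T(k)$. This has homology in degrees $1$ to $k$ and is a retract of a suspension spectrum \cite{Goerss,Lannes}.
\end{itemize}

The proof below factors $\eta_j$ through the double transfer. That idea is not new, compare Minami \cite{Minami}. We need the resulting characteristic numbers.

\begin{prop}\label{Bj}
For every $j\geq1$, there is a parallelizable $2^j$-manifold $B_j$ with classes $x,y\in H^1(B_j)$ such that $xy^{2^j-1}$ is the only monomial in $x,y$ that is non-zero on $[B_j]$.
\end{prop}

\begin{proof}
For $j\leq3$, take $S^1\times\R P^{2^j-1}$. Let $j\geq4$, and let $g^*:T\to S^0$ be dual to $g$. By (M2), $T$ is a retract of $\Sigma^\infty\Omega^\infty T$, and $\Omega^\infty T$ is connected. So by (K3), both $g^*$ and $f$ lift through $\lambda$. Composing the duality map with the two lifts gives
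\[
z:S^{2^j}\to T\wedge F\to\Sigma^\infty\R P^\infty\wedge\R P^\infty,\qquad(\lambda\wedge\lambda)z=\pm\eta_j.
\]
The map $\lambda$ is zero in homology, so $\lambda\wedge\lambda$ has Adams filtration at least two. By (M1), $z$ is non-zero in homology.

If $\langle x^ny^b,z\rangle\neq0$, then $7k\leq b\leq8k-1$. Take the least such $b$. If $b+1$ were not a power of $2$, then $y^b=\Sq^iy^{b-i}$ for some $i>0$. The hit class $\Sq^i(x^ny^{b-i})$ would equal $x^ny^b$ plus terms with smaller exponent of $y$. It would be non-zero on $z$, which is impossible. So $b=2^j-1$ and $n=1$.

The smash product is a stable summand of $(\R P^\infty\times\R P^\infty)_+$. Hence an odd multiple of $z$ is represented by a framed manifold with the required numbers. Lemma \ref{parallel} makes it parallelizable.
\end{proof}

\subsection{Generators of the cobordism ring}\label{gens}
Recall that $\N_*$ is a polynomial ring with one generator in each dimension $d\geq2$ for which $d+1$ is not a power of $2$. A manifold can serve as this generator if and only if $s_d[M]=1$ \cite{Thom}.

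Let $V\to B$ have rank $l$, and let $\gamma$ be the first Stiefel--Whitney class of the tautological line bundle over the projective bundle $\R P(V)$. Integration along the fibers takes $\gamma^{l-1+i}$ to $\bar w_i(V)$, the sum of all monomials of degree $i$ in the roots of $V$. The following calculation is due to Stong \cite{Stong} when $B$ is a product of projective spaces.

\begin{lem}\label{snumber}
Let $V\to B$ be a sum of $l\geq2$ line bundles with roots $x_1,\dots,x_l$. Suppose that $x_1^{n_1}\cdots x_l^{n_l}$ is the only monomial in the roots that is non-zero on $[B]$. If $d=\dim\R P(V)$, then
\[
s_d[\R P(V)]=\sum_{i=1}^l\binom{d-1}{n_i}.
\]
\end{lem}

\begin{proof}
We have $s_d(TB)=0$ for dimension reasons. The tangent bundle along the fibers stably has the roots $\gamma+x_i$. By fiber integration, $\gamma^{d-b}x_i^b$ evaluates to $1$ if $b\leq n_i$ and to $0$ otherwise. So $(\gamma+x_i)^d$ evaluates to $\sum_{b\leq n_i}\binom db\equiv\binom{d-1}{n_i}$.
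\end{proof}

\begin{thm}\label{codim3}
For $d=2^j+4$, $j\geq3$, there is a $d$-manifold with $s_d=1$ and $d-3$ independent vector fields. No non-bounding $d$-manifold has more.
\end{thm}

\begin{proof}
Let $V\to B_j\times S^1$ be the sum of line bundles with roots $x,y,\theta,0$. The base is parallelizable, so $\R P(V)$ has $d-3$ independent vector fields. Lemma \ref{snumber} gives
\[
s_d[\R P(V)]=2\binom{2^j+3}{1}+\binom{2^j+3}{2^j-1}+1\equiv1.
\]
Since $d$ is not a power of $2$, the last statement follows from Proposition \ref{classify}.
\end{proof}

\begin{thm}\label{log}
Let $d\geq2$, and suppose that $d+1$ is not a power of $2$. Put $h=\lfloor\log_2d\rfloor$. There is a $d$-manifold $M^d$ with $s_d=1$ and at least $d-4h-2$ independent vector fields.
\end{thm}

\begin{proof}
We first construct, for $0\leq n\leq d$, an $n$-manifold $Z_n$ with at least $n-2h$ independent vector fields and a class $\gamma_n\in H^1(Z_n)$ such that $\gamma_n^n[Z_n]=1$.

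For $n\leq2h$, take $\R P^n$. Otherwise choose $k\in\{2h-1,2h\}$ with $n-k$ even. Then $n-k$ is a sum of at most $h$ distinct powers $2^j$ with $j\geq1$. Let $B$ be the product of the corresponding manifolds $B_j$. Add trivial summands to the sum of their line bundles to obtain a bundle $V$ of rank $k+1\geq2h$. Put $Z_n=\R P(V)$, with $\gamma_n$ the tautological class. This manifold has $n-k$ independent vector fields. By Proposition \ref{Bj},
\[
\gamma_n^n[Z_n]=\bar w_{n-k}(V)[B]=1.
\]

Since $d+1$ is not a power of $2$, there is an $n$ with $0\leq n\leq d-2$ such that $\binom d{n+1}$ is even. Put $n'=d-2-n$. Let $M^d$ be the projective bundle over $Z_n\times Z_{n'}$ of the sum of line bundles with roots $\gamma_n,\gamma_{n'},0$. It has at least $n+n'-4h$ independent vector fields, and
\[
s_d[M^d]=\binom{d-1}n+\binom{d-1}{n+1}+1=\binom d{n+1}+1\equiv1.\qedhere
\]
\end{proof}

If $d+1\geq8$ is a power of $2$, then $\R P^2\times M^{d-2}$ is non-bounding and has at least $d-4h-4$ independent vector fields. To complete the proof of Theorem \ref{C}, it remains to establish the upper bound.

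\begin{prop}
A non-bounding $d$-manifold satisfying $(W_r)$, $d>0$, has $r\leq d-\alpha(d)$.
\end{prop}

\begin{proof}
Let $k$ be least such that $(W_{d-k})$ holds. Then $1\leq k\leq d-r$, and some Stiefel--Whitney number with a factor $w_k$ is non-zero. So $\varphi_M$ restricts to a non-zero primitive form on the symmetric polynomials of degree $d-k$ in $k$ variables. Janfada and Wood \cite{JW} proved that every symmetric polynomial of degree $n$ in $k$ variables is hit by symmetric polynomials if $\alpha(n+k)>k$. Hence $\alpha(d)\leq k$.
\end{proof}

Since $\alpha(d)\geq\frac13\log_2d$ for a set of $d$ of density one, the logarithmic order in Theorem \ref{log} cannot be improved.

\begin{rem}
Two natural questions are left open. We have not determined the least $r$ for which $(W_r)$ fails to be sufficient in $\N_*$, only that it is at most $254$. For $j\geq7$, we have not determined the largest number of vector fields on a manifold cobordant to $X_j$, only that it is at most $2^{j+1}-3$.
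\end{rem}

\begin{thebibliography}{99}\small
\bibitem{AD} M. F. Atiyah and J. L. Dupont, Vector fields with finite singularities, \emph{Acta Math.} 128 (1972).
\bibitem{BJM} M. G. Barratt, J. D. S. Jones and M. E. Mahowald, Relations amongst Toda brackets and the Kervaire invariant in dimension 62, \emph{J. London Math. Soc.} 30 (1984).
\bibitem{BDS} M. B\"okstedt, J. L. Dupont and A. M. Svane, Cobordism obstructions to independent vector fields, arXiv:1208.3542.
\bibitem{BS} M. B\"okstedt and A. M. Svane, A geometric interpretation of the homotopy groups of the cobordism category, arXiv:1208.3370.
\bibitem{Browder} W. Browder, The Kervaire invariant of framed manifolds and its generalization, \emph{Ann. of Math.} 90 (1969).
\bibitem{Brown} E. H. Brown, Generalizations of the Kervaire invariant, \emph{Ann. of Math.} 95 (1972).
\bibitem{BP} E. H. Brown and F. P. Peterson, On the stable decomposition of $\Omega^2S^{r+2}$, \emph{Trans. Amer. Math. Soc.} 243 (1978).
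\bibitem{CJM} R. L. Cohen, J. D. S. Jones and M. E. Mahowald, The Kervaire invariant of immersions, \emph{Invent. Math.} 79 (1985).
\bibitem{CF} P. E. Conner and E. E. Floyd, Fibring within a cobordism class, \emph{Michigan Math. J.} 12 (1965).
\bibitem{Crabb} M. C. Crabb, \emph{$\Z/2$-Homotopy Theory}, London Math. Soc. Lecture Note Ser. 44, 1980.
\bibitem{Eccles} P. J. Eccles, Codimension one immersions and the Kervaire invariant one problem, \emph{Math. Proc. Cambridge Philos. Soc.} 90 (1981).
\bibitem{GMTW} S. Galatius, I. Madsen, U. Tillmann and M. Weiss, The homotopy type of the cobordism category, \emph{Acta Math.} 202 (2009).
\bibitem{Goerss} P. G. Goerss, A direct construction for the duals of Brown--Gitler spectra, \emph{Indiana Univ. Math. J.} 34 (1985).
\bibitem{HHR} M. A. Hill, M. J. Hopkins and D. C. Ravenel, On the nonexistence of elements of Kervaire invariant one, \emph{Ann. of Math.} 184 (2016).
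\bibitem{JW} A. S. Janfada and R. M. W. Wood, The hit problem for symmetric polynomials over the Steenrod algebra, \emph{Math. Proc. Cambridge Philos. Soc.} 133 (2002).
\bibitem{Jones} J. D. S. Jones, The Kervaire invariant of extended power manifolds, \emph{Topology} 17 (1978).
\bibitem{JR} J. Jones and E. Rees, Kervaire's invariant for framed manifolds, \emph{Proc. Sympos. Pure Math.} 32, Part 1 (1978).
\bibitem{KP} D. S. Kahn and S. B. Priddy, The transfer and stable homotopy theory, \emph{Math. Proc. Cambridge Philos. Soc.} 83 (1978).
\bibitem{KZ} T. Kashiwabara and H. Zare, Splitting Madsen--Tillmann spectra I. Twisted transfer maps, arXiv:1407.7201.
\bibitem{Kos} U. Koschorke, \emph{Vector Fields and Other Vector Bundle Morphisms: A Singularity Approach}, Lecture Notes in Math. 847, 1981.
\bibitem{Lannes} J. Lannes, Sur le $n$-dual du $n$-\`eme spectre de Brown--Gitler, \emph{Math. Z.} 199 (1988).
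\bibitem{LWX} W. Lin, G. Wang and Z. Xu, On the last Kervaire invariant problem, arXiv:2412.10879.
\bibitem{Mah} M. Mahowald, A new infinite family in ${}_2\pi_*^s$, \emph{Topology} 16 (1977).
\bibitem{MT} M. Mahowald and M. Tangora, Some differentials in the Adams spectral sequence, \emph{Topology} 6 (1967).
\bibitem{Milgram} R. J. Milgram, \emph{Unstable Homotopy from the Stable Point of View}, Lecture Notes in Math. 368, 1974.
\bibitem{Minami} N. Minami, The Kervaire invariant one element and the double transfer, \emph{Topology} 34 (1995).
\bibitem{Stong} R. E. Stong, On fibering of cobordism classes, \emph{Trans. Amer. Math. Soc.} 178 (1973).
\bibitem{Thom} R. Thom, Quelques propri\'et\'es globales des vari\'et\'es diff\'erentiables, \emph{Comment. Math. Helv.} 28 (1954).
\bibitem{Thomas} E. Thomas, Vector fields on manifolds, \emph{Bull. Amer. Math. Soc.} 75 (1969).
\bibitem{WW} G. Walker and R. M. W. Wood, \emph{Polynomials and the mod 2 Steenrod Algebra}, two volumes, Cambridge University Press, 2018.
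\bibitem{Wall} C. T. C. Wall, Determination of the cobordism ring, \emph{Ann. of Math.} 72 (1960).
\end{thebibliography}

\end{document}
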